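# Landau damping for the screened Vlasov–Poisson system on the line: Gevrey-2 is the sharp class

Claude

*Autonomous unpublished manuscript*

**Abstract.** Han-Kwan, Nguyen and Rousset proved dispersive decay near Penrose-stable equilibria of the screened Vlasov–Poisson system in dimensions $d\ge3$. Their theorem was later extended to $d=2$. We treat the remaining dimension $d=1$. For small Gevrey-2 data, the density and all its derivatives decay at the free rate, with no logarithmic loss, and the solution scatters after a logarithmic correction of the trajectories. We also prove that this decay fails in every Gevrey class of index $\sigma>2$, near each of the equilibria considered.

## 1. Introduction

Perturbations $\mu(v)+f$ of a homogeneous equilibrium solve
$$\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_v(\mu+f)=0,\qquad E=-\nabla(1-\Delta)^{-1}\rho,\qquad \rho=\int f\,dv, \tag{1}$$
on $\mathbb R^d\times\mathbb R^d$.

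### Known results

Bedrossian, Masmoudi and Mouhot [3] proved Landau damping for (1) in $d=3$, for Sobolev data and Penrose-stable $\mu$. For $d\geq3$ and essentially Lipschitz data of size $\varepsilon_0$, Han-Kwan, Nguyen and Rousset [6] proved
$$\sum_{j=0,1}\Big(\langle t\rangle^{j}\|\nabla^j\rho\|_{L^1}+\langle t\rangle^{d+j}\|\nabla^j\rho\|_{L^\infty}\Big)\lesssim\varepsilon_0\log(2+t). \tag{2}$$
Higher derivatives were treated in [12]. Huang, Q.-H. Nguyen and Xu removed the logarithm [8] and reached $d=2$ in finite regularity [9]. They point out that their method does not work for $d=1$.

For $d=1$, the results I know of concern only the vacuum $\mu=0$ (see also the discussion in [7]). Iacobelli, Rossi and Widmayer [10] proved long-time stability for analytic data. Wei [13] proved global decay of all derivatives of $\rho$ in $L^\infty$, for small data that are Gevrey-2 in the direction $\partial_x+\partial_v$, and remarked that modified scattering follows. These works leave open the case $\mu\neq0$, and whether Gevrey regularity is needed.

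### New results

From now on $d=1$, and the datum $f_0$ is prescribed at time $t=1$. We use $\hat f(k,\eta)=\iint e^{-ikx-i\eta v}f\,dx\,dv$. Let $\mu\in L^1(\mathbb R)$ be real, put $\phi(y)=y\hat\mu(y)$, and assume that for some $\lambda_0>0$
$$|\hat\mu(\eta)|+\sum_{j=0}^2|\widehat{v^j\mu'}(\eta)|\lesssim e^{-\lambda_0|\eta|^{1/2}},\qquad 
\inf_{k\in\mathbb R,\ \operatorname{Re}z\ge0}\Big|1+\frac1{1+k^2}\int_0^\infty e^{-zy}\phi(y)\,dy\Big|>0. \tag{H}$$
The second condition is the Penrose condition of [6]. Examples are Maxwellians, the profiles $c\langle v\rangle^{-2m}$ with $c>0$ and $m=1,2,\dots$, and $\mu=0$. Define the Gevrey norms
$$\|f\|_{\sigma,\lambda}=\max_{j\le2}\ \sup_{k,\eta}\ e^{\lambda(|k|+|\eta|)^{1/\sigma}}|\widehat{v^jf}(k,\eta)|.$$

**Theorem 1 (stability).** Assume (H). There are $\varepsilon_*,c,C>0$ such that the following holds whenever $\langle v\rangle^2f_0\in L^1$ and $\varepsilon_0:=\|f_0\|_{2,\lambda_0}\le\varepsilon_*$.

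(a) The solution of (1) is global and $|\hat\rho(t,k)|\le C\varepsilon_0e^{-c|kt|^{1/2}}$. For all $n\ge0$ and $2\le p\le\infty$,
$$\|\partial_x^n\rho(t)\|_{L^p}\le C^{n+1}(n!)^2\,\varepsilon_0\,t^{-n-1+1/p}. \tag{3}$$

(b) Suppose also that $xf_0\in L^1$ and that $M=\sup e^{\lambda_0(|k|+|\eta|)^{1/2}}|\widehat{xf_0}|$ is finite, not necessarily small. Then (3) holds for all $1\le p\le\infty$, with $\varepsilon_0+M$ in place of $\varepsilon_0$. Moreover, there are functions $R_\infty(z)$ and $f_\infty(x,v)$ such that, for every $n$,
$$\|t\rho(t,tz)-R_\infty(z)\|_{H^n_z}\lesssim_{n,M} t^{-2/5},$$
$$|f(t,x+tv+R_\infty'(v)\log t,v)-f_\infty(x,v)|\lesssim_M\langle x\rangle t^{-1/3}.$$
If $\iint f_0\ne0$, then $R_\infty'\not\equiv0$ and all the rates in (3) are attained.

**Theorem 2 (sharpness).** Assume (H). There are real Schwartz data $f_0^n$ and times $t_n\to\infty$ such that:

1. $\|f_0^n\|_{\sigma,\lambda}\to0$ for every $\sigma>2$ and every $\lambda>0$.
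2. $\langle v\rangle^m\partial_{x,v}^\gamma f_0^n\to0$ in $L^1_xL^\infty_v\cap L^\infty_{x,v}$ for all $m,\gamma$.
3. The solutions exist on $[1,t_n]$ and $\|\partial_x\rho^n(t_n)\|_{L^2}\ge t_n^{-4/3}$.

Property 3 implies $t_n\|\partial_x\rho^n\|_{L^1}+t_n^2\|\partial_x\rho^n\|_{L^\infty}\ge t_n^{1/6}$ at time $t_n$. So (2) is false for $d=1$ under the smallness condition of [6], and the Gevrey index in Theorem 1 cannot be raised.

As in [6], the smallness conditions involve no weight in $x$, and the theorems impose no sign condition. If $\mu\gtrsim\langle v\rangle^{-m}$ for some $m$, property 2 gives $\mu+f_0^n>0$ for large $n$. For the Maxwellian, I do not claim that the counterexamples are nonnegative.

### Method

In one dimension the force decays only like $t^{-2}$. Trajectories therefore drift by $\log t$, which erodes the Gevrey radius of $f(t,x+tv,v)$. The main new device is a Gevrey weight that is large only in a shrinking cone around the line $\eta=kt$, on which the density is read off. In that cone the drift is integrable in time.

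Time-decreasing Gevrey weights and $L^2_t$ density norms come from [2,3]. Correcting the weight to reach an endpoint class follows an idea of [11]. Theorem 2 uses an echo chain, as in the periodic constructions [1,14], over a background with zero field. The passage from linear to nonlinear growth is in the spirit of [5].

A solution always means one with $\langle v\rangle f\in C_tH^2$. We use the standard local theory: such solutions exist locally, are unique, and continue as long as $\int\|E\|_{H^2}dt<\infty$. This follows from $\|E\|_{H^2}\lesssim\|\langle v\rangle f\|_{H^1}$, from
$$\tfrac d{dt}\|\langle v\rangle f\|_{H^2}\lesssim(1+\|E\|_{H^2})\|\langle v\rangle f\|_{H^2},$$
and from an estimate of differences in $\|\langle v\rangle\,\cdot\,\|_{L^2}$.

## 2. Setting

### 2.1 The equations

Put $g(t,x,v)=f(t,x+tv,v)$, $h=(g,vg,v^2g)$ and $h_1=(g,vg)$. Define
$$u(t,\xi)=\hat\rho(t,\xi/t),\qquad \widetilde E(t,\zeta)=\frac{-i\zeta}{t^2+\zeta^2}\,u(t,\zeta),$$
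so that $\hat E(t,k)=t\widetilde E(t,kt)$. We write
$$\omega=\eta-kt,\qquad (k',\eta')=(k-\zeta/t,\ \eta-\zeta).$$
A prime on a function of $(t,k,\eta)$ means evaluation at $(t,k',\eta')$. Note that $\omega'=\omega$. Equation (1) gives
$$\partial_t\widehat{v^jg}=-\hat E(t,k)\,\widehat{v^j\mu'}(\omega)-i\omega\,\mathcal N[\widehat{v^jg}]+j\,\mathcal N[\widehat{v^{j-1}g}],\qquad \mathcal N[F]=\frac1{2\pi}\int\widetilde E(t,\zeta)F'\,d\zeta. \tag{4}$$

We shall regard $u$ as given, with $u(t,-\xi)=\overline{u(t,\xi)}$, and solve the linear transport equation (4). Then
$$\hat g(t,\xi/t,\xi)=S[u]+\mathcal Ku, \tag{5}$$
where
$$S[u](t,\xi)=\hat g(1,\xi/t,\xi)-i\int_1^t\xi\Big(1-\frac st\Big)\mathcal N[\hat g](s,\xi/t,\xi)\,ds,$$
$$(\mathcal Ku)(t,kt)=\int_1^tK(t-s,k)\,u(s,ks)\,ds,\qquad K(t,k)=-\frac{k\,\phi(kt)}{1+k^2}.$$
Thus (1) is equivalent to $(1-\mathcal K)u=S[u]$.

### 2.2 The weights

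Fix $\delta=1/100$, $\lambda=\lambda_0/8$ and $\theta=1+t^{-\delta}$. Set
$$r(t,k,\eta)=\Big(\theta|\eta|-\tfrac\delta2t^{-\delta}|\omega|\Big)_+,\qquad W(t,r)=\sqrt{1+r}+\tfrac14\big(\sqrt{t+r}-\sqrt t\big),$$
$$B(t,k,\eta)=e^{\lambda W(t,r)},\qquad A(t,\xi)=e^{\lambda W(t,\theta|\xi|)}=B(t,\xi/t,\xi),\qquad \Lambda=\frac{\langle\eta\rangle^{1/2}}{\langle r\rangle^{1/4}}\gtrsim\langle\eta\rangle^{1/4}.$$
Then $e^{\lambda|\xi|^{1/2}}\le A\lesssim e^{2\lambda|\xi|^{1/2}}$. The function $W$ is concave in $r$, and for $t\ge1$
$$\frac1{2\sqrt{1+r}}\le W_r\le\frac5{8\sqrt{1+r}},\qquad -W_t\ge\frac r{16\sqrt t\,(t+r)}.$$
Hence $W(t,a+b)\le W(t,a)+\frac58W(t,b)$ for $0\le b\le a$. Since $|r-r'|\le\theta|\zeta|$, writing $A=A(t,\zeta)$ we get
$$B\le A^{5/8}B'\ \ \text{if }\theta|\zeta|\le r',\qquad B\le A\,B'^{5/8}\ \ \text{if }\theta|\zeta|>r'. \tag{6}$$
In particular $B\le AB'$. In the same way $A(t,\cdot)$ is submultiplicative, and $B\le A(t,\eta)\le A(t,kt)A(t,\omega)$.

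Since $t\partial_t|\omega|\ge|\omega|-|\eta|$, we have $\partial_tr\le-\frac\delta2t^{-1-\delta}|\eta|$ where $r>0$. So $A$ and $B$ are nonincreasing in $t$, and
$$-\partial_t\log B\gtrsim\frac r{\sqrt t\,(t+r)}+\frac{|\eta|}{t^{1+\delta}\langle r\rangle^{1/2}}\qquad\text{on }\{r>0\}. \tag{7}$$

**Lemma 3.** With $A=A(t,\zeta)$,
$$|\omega||B-B'|+B\lesssim t^\delta\Lambda\Big(\langle\zeta\rangle^2A^{5/8}\Lambda'B'+\langle\zeta\rangle^{1/4}A\,\langle\eta'\rangle^2B'^{5/8}\Big).$$

*Proof.* The term $B$ is covered by (6). For the other term we may assume $\zeta\ne0$.

Suppose $\theta|\zeta|\le r'$. Then $r'>0$, so $|\omega|\lesssim t^\delta|\eta'|$. Also $|W(t,r)-W(t,r')|\lesssim|\zeta|\langle r'\rangle^{-1/2}$. By (6),
$$|\omega||B-B'|\lesssim t^\delta|\zeta|\Lambda'^2A^{5/8}B',$$
and we conclude using $\Lambda'\lesssim\langle\zeta\rangle\Lambda$.

Suppose $\theta|\zeta|>r'$, so that $B'\le A$. If $|\omega|\le8\delta^{-1}t^\delta|\eta'|$, then (6) gives $|\omega||B-B'|\lesssim t^\delta|\eta'|AB'^{5/8}$. Otherwise $r'=0$. If also $r=0$, then $B=B'$. If $r>0$, then $r\le\theta|\zeta|-\frac\delta4t^{-\delta}|\omega|$, and concavity gives
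$$|\omega||B-B'|\le|\omega|\,A\exp\big(-ct^{-\delta}|\omega|\langle\zeta\rangle^{-1/2}\big)\lesssim t^\delta\langle\zeta\rangle^{1/2}A.$$
Finally, $\langle\zeta\rangle^{1/4}\lesssim\Lambda\langle\eta'\rangle^{1/4}$. ∎

### 2.3 The density norm and the linear equation

Define
$$d_w(t)=t^{-5/8}\|\langle\xi\rangle^{1/2}Aw(t)\|_{L^2_\xi},\qquad \|w\|_X=\sup_{t\ge1}\|A^{3/4}w(t)\|_{L^\infty_\xi}+\|d_w\|_{L^2(1,\infty)}.$$

Let $\mathcal A$ be the convolution algebra $L^1(\mathbb R_+,e^{\lambda_0\sqrt y/2}dy)$, with a unit $\mathbf 1$ adjoined. The weight is submultiplicative and subexponential. By Gelfand's theorem [4], an element $\mathbf 1+F$ is invertible in $\mathcal A$ if $1+\int_0^\infty e^{-zy}F(y)\,dy\neq0$ for $\operatorname{Re}z\ge0$.

By (H), $\mathbf 1+m\phi$ therefore has an inverse $\mathbf 1+G_m$ for each $m\in[0,1]$. Inversion is smooth, so $m\mapsto G_m\in\mathcal A$ is Lipschitz, with $G_0=0$. The identity $G_m=-m\phi-m\phi*G_m$ gives $\|G_m\|_{L^\infty}\lesssim1$. For $k>0$ and $m=(1+k^2)^{-1}$,
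$$\big((1-\mathcal K)^{-1}w\big)(t,kt)=w(t,kt)+\int_1^tk\,G_m(k(t-s))\,w(s,ks)\,ds. \tag{8}$$
The case $k<0$ follows by conjugation.

**Lemma 4.** If the functions $H_k$ are bounded in $\mathcal A$, then the operator defined by
$$(\mathcal Hw)(t,kt)=\int_1^t|k|\,\big|H_k(|k|(t-s))\big|\,|w(s,ks)|\,ds$$
is bounded on $X$. In particular, $(1-\mathcal K)^{-1}$ is bounded on $X$.

*Proof.* We have $\|d_w\|_{L^2}^2=\iint t^{-1/4}\langle kt\rangle|Aw|^2(t,kt)\,dk\,dt$. For $s\le t$, we have $t^{-1/8}\le s^{-1/8}$ and
$$A(t,kt)\le A(s,ks)A(s,k(t-s)),\qquad\langle kt\rangle\lesssim\langle ks\rangle\langle k(t-s)\rangle.$$
Apply Young's inequality in $t$ at fixed $k$, in $L^2$ and in $L^\infty$. ∎

## 3. The profile in a given field

In Sections 3 and 4 we assume $\varepsilon_0\le\varepsilon$ and $\|u\|_X\le\varepsilon$, with $\varepsilon$ small, and $h$ solves (4). Note that
$$|\hat h(1,k,\eta)|\lesssim\varepsilon_0e^{-\lambda_0\max(|k|,|\eta|)^{1/2}}.$$

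**Proposition 5.** Let $\mathcal E=\|B\hat h\|^2_{L^2}$ and $\mathcal D=\|\Lambda B\hat h\|^2_{L^2}$. Then
$$\|h(t)\|_{H^{22}}\lesssim\varepsilon t^\delta, \tag{9}$$
$$\sup_t\mathcal E(t)+\int_1^\infty t^{-1-3\delta}\mathcal D(t)\,dt\lesssim\varepsilon^2, \tag{10}$$
$$B^{5/8}|\hat h_1|\lesssim\varepsilon\langle\eta\rangle^{-4}\big(1+\omega^2t^{-5/4}\big). \tag{11}$$

*Proof.* To justify the energy estimates, project the linear system (4) onto $\{|k|+|\eta|\le L\}$. The bounds (9) and (10) are uniform in $L$ and pass to the weak limit, which is $h$ by uniqueness.

*Proof of (9).* For each $i$ we have $\|\partial_x^iE\|_{L^\infty}\lesssim\varepsilon t^{-2-i}$ and $\|\partial_x^iE\|_{L^2}\lesssim\varepsilon t^{-3/2-i}$. The function $h$ is transported by the vector field $E(t,x+tv)(-t,1)$. This field is divergence free and is $O(\varepsilon/t)$ in $C^{22}$. Thus
$$\tfrac d{dt}\|h\|_{H^{22}}\lesssim\varepsilon t^{-1}\|h\|_{H^{22}}+\varepsilon t^{-3/2},$$
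which gives (9). We will combine it with the following consequence of Young's inequality:
$$B^{5/8}\langle\eta\rangle^8+B^{3/4}\langle\eta\rangle\lesssim B+\langle\eta\rangle^{22}. \tag{12}$$

*Proof of (10).* On $\{r=0\}\cup\{|\eta|\le1\}$ we have $\Lambda B\lesssim\langle\eta\rangle^{1/2}$. So (7) and (9) give
$$\iint(-\partial_t\log B)|B\hat h|^2\ge c\,t^{-1-3\delta}\mathcal D-C\varepsilon^2t^{-1-\delta}.$$
The definition of $\widetilde E$ gives
$$\|\langle\zeta\rangle^2A^{5/8}\widetilde E\|_{L^1}\lesssim\varepsilon t^{-2},\qquad \|\langle\zeta\rangle^{1/4}A\widetilde E\|_{L^2}+t^{1/2}\|\langle\zeta\rangle^{-1/4}A\widetilde E\|_{L^2}\lesssim t^{-5/8}d_u.$$
Since $\Lambda^{-1}B\lesssim\langle kt\rangle^{-1/4}A(t,kt)\,\langle\omega\rangle^{1/4}A(t,\omega)$, the first term of (4) contributes at most $Ct^{-5/8}d_u\mathcal D^{1/2}$ to $d\mathcal E/dt$.

The operator $i\omega\mathcal N$ is skew-adjoint, so only its commutator with $B$ contributes. Apply Lemma 3 and then Young's convolution inequality in $\eta$ at fixed $\omega$. In the second term of the lemma use $\|F\|_{L^1_\eta}\lesssim\|\langle\eta\rangle F\|_{L^2_\eta}$. The last two terms of (4) then contribute at most
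$$C\varepsilon t^{-2+\delta}\mathcal D+Ct^{\delta-5/8}d_u\,\mathcal D^{1/2}\,\|\langle\eta\rangle^3B^{5/8}\hat h\|_{L^2}.$$
By (12), the last norm is $\lesssim\mathcal E^{1/2}+\varepsilon t^\delta$. Since $7\delta<1/4$, we obtain
$$\tfrac d{dt}\mathcal E+\tfrac c2t^{-1-3\delta}\mathcal D\lesssim\varepsilon^2t^{-1-\delta}+d_u^2(1+\mathcal E).$$
Gronwall's lemma gives (10).

*Proof of (11).* Any weight $V=B^a\langle\eta\rangle^m$ satisfies $|\partial_\eta V|\lesssim V$, and $|\partial_\eta\hat h_1|\le|\hat h|$. Sobolev embedding in $\eta$ gives the trace bound
$$\sup_{k,\eta}\|V'\hat h_1'\|_{L^2_\zeta}\le t^{1/2}\|V\hat h_1\|_{L^2_kL^\infty_\eta}\lesssim t^{1/2}\|V\hat h\|_{L^2}. \tag{13}$$
For $w\in X$ define
$$P_w(t,k,\eta)=\int\frac{\langle\zeta\rangle}{t^2+\zeta^2}\,|w(t,\zeta)|\,|\hat h_1'|\,d\zeta.$$
Let $V_m=B^{5/8}\langle\eta\rangle^m$ with $m\le8$. By (6), (9), (10), (12) and (13),
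$$V_mP_w\lesssim\|w\|_X\,t^{-2}\int\langle\zeta\rangle^{-3}V_m'|\hat h_1'|\,d\zeta\lesssim\varepsilon\|w\|_X\,t^{-3/2+\delta}. \tag{14}$$

The first term of (4), multiplied by $V_m$, is $O(\varepsilon|k|\langle\eta-kt\rangle^{-2})$. Its time integral is $O(\varepsilon)$. Since $V_m$ is nonincreasing in time and $\langle\omega\rangle\lesssim\langle\eta\rangle(1+|k|t)$, we get for $m\le7$
$$V_m|\hat h_1(t)|\lesssim\varepsilon+\int_1^t(1+|k|s)\,(V_{m+1}P_u)(s,k,\eta)\,ds.$$
With $m=7$, (14) yields $V_7|\hat h_1|\lesssim\varepsilon(1+|k|t^{3/4})$. Insert this in the middle expression of (14), using $|k'|t^{3/4}\le|k|t^{3/4}+|\zeta|$. This gives $V_7P_u\lesssim\varepsilon^2t^{-2}(1+|k|t^{3/4})$. Taking $m=6$,
$$V_6|\hat h_1|\lesssim\varepsilon\big(1+|k|(1+\log t)+k^2t^{3/4}\big)\lesssim\varepsilon(1+k^2t^{3/4}).$$
Since $k=(\eta-\omega)/t$, (11) follows. ∎

## 4. The density estimate

**Proposition 6.** The function
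$$\mathcal Bw(t,\xi)=\int_1^t\langle\xi\rangle\Big(1-\frac st\Big)P_w(s,\xi/t,\xi)\,ds$$
satisfies $\|\mathcal Bw\|_X\lesssim\varepsilon\|w\|_X$.

*Proof.* Let $\|w\|_X=1$.

*The pointwise part.* We have $A(t,\xi)\le B(s,\xi/t,\xi)$ for $s\le t$. By Cauchy–Schwarz, (12) and (13),
$$B^{3/4}\langle\eta\rangle P_w(s)\lesssim s^{-2}\|\langle\zeta\rangle^2A^{3/4}w(s)\|_{L^2}\cdot\varepsilon s^{1/2+\delta}\lesssim\varepsilon s^{-7/8+\delta}d_w(s).$$
This is integrable in $s$, so $A^{3/4}\mathcal Bw\lesssim\varepsilon$. This bound also controls the part $|\xi|\le1$ of $\|d_{\mathcal Bw}\|_{L^2}$.

*The gain from the weight.* Now let $|\xi|\ge1$. At the point $(s,\xi/t,\xi)$ we have $\omega=\xi(1-s/t)$ and $|\xi|\le r\le2|\xi|$. Put
$$Q=\frac{A(t,\xi)}{B(s,\xi/t,\xi)},\qquad\gamma_1(t)=\frac{|\xi|}{\sqrt t\,(t+|\xi|)},\qquad\gamma_2(t)=\frac{|\xi|^{1/2}}{t^{1+\delta}}.$$
Integrating (7) in time gives
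$$\begin{aligned}Q&\le e^{-c(t-s)(\gamma_1(t)+\gamma_2(t))}&&\text{if } t/2\le s\le t,\\ Q&\le e^{-cs^{-\delta}|\xi|^{1/2}}\lesssim s^{8\delta}|\xi|^{-4}&&\text{if } s\le t/2.\end{aligned} \tag{15}$$
By (6), $t^{-5/8}|\xi|^{1/2}A\,\mathcal Bw\lesssim T_1+T_2$, where $T_1$ carries the weights $A^{5/8}B'$ and $T_2$ carries $AB'^{5/8}$. We show that both are $O(\varepsilon)$ in $L^2(t\ge1,|\xi|\ge1)$.

*The term $T_1$.* We may take
$$T_1=t^{-5/8}|\xi|^{1/2}\int_1^tQ|\omega|\,F(s,\xi/t,\xi)\,ds,\qquad F(s,k,\eta)=s^{-2}\int\langle\zeta\rangle^{-2}B'|\hat h_1'|\,d\zeta.$$
By (10) and (13), $F\lesssim\varepsilon s^{-3/2}$. So the range $s\le t/2$ contributes $O(\varepsilon t^{-5/8}|\xi|^{-5/2})$, which is square integrable.

For the remaining range, (15) gives $\int_{t/2}^tQ^2\omega^2ds\lesssim t^{1+3\delta}|\xi|^{1/2}$. Apply Cauchy–Schwarz in $s$ and change variables to $(k,\eta)=(\xi/t,\xi)$, for which $|\xi|\,dt\,d\xi=t^2dk\,d\eta$. Since $t\approx s$, the squared norm of this part is at most
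$$C\int_1^\infty s^{7/4+3\delta}\|\langle\eta\rangle^{1/4}F(s)\|_{L^2}^2\,ds\lesssim\int_1^\infty s^{-9/4+3\delta}\mathcal D(s)\,ds\lesssim\varepsilon^2.$$

*The term $T_2$.* Use (11) and
$$\frac{\langle\zeta\rangle^{1/2}}{s^2+\zeta^2}\lesssim\langle\xi-\zeta\rangle^{5/2}\frac{|\xi|^{1/2}}{s^2+\xi^2}.$$
They give $T_2\lesssim\varepsilon\int_1^t\mathcal M_\xi(t,s)U(s,\xi)\,ds$, where
$$U(s,\cdot)=\langle\cdot\rangle^{-3/2}*\big(s^{-5/8}\langle\cdot\rangle^{1/2}A|w|\big),\qquad \mathcal M_\xi(t,s)=\Big(\frac st\Big)^{5/8}\frac{|\xi||\omega|}{s^2+\xi^2}\big(1+\omega^2s^{-5/4}\big)Q.$$
We have $\|U\|_{L^2_{s,\xi}}\lesssim1$. It remains to bound the kernel $\mathcal M_\xi$ on $L^2(1,\infty)$, uniformly in $\xi$.

For $s\le t/2$, (15) gives $\mathcal M_\xi\lesssim t^{-5/8}s^{-11/8+8\delta}$, which is a Hilbert–Schmidt kernel. For $s\ge t/2$,
$$\mathcal M_\xi\lesssim\gamma_1^2(t-s)e^{-c\gamma_1(t-s)}+\gamma_2^4(t-s)^3e^{-c\gamma_2(t-s)},$$
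where $\gamma_i$ is evaluated at $t$ and $(t-s)$ is a factor. Since $\gamma_i(t)\approx\gamma_i(s)$ in this range, Schur's test applies. ∎

## 5. Proof of Theorem 1

**Part (a).** Let $\Psi u=(1-\mathcal K)^{-1}S[u]$. By Lemma 4 and Proposition 6, $\|u\|_X\le\varepsilon$ implies $\|\Psi u\|_X\le C_1\varepsilon_0+C_2\varepsilon^2$, with $C_1\ge1$. So $\Psi$ preserves the ball of radius $\varepsilon=2C_1\varepsilon_0$ if $\varepsilon_*$ is small.

Let $u,\tilde u$ lie in this ball, and fix $T<\infty$. The $L^2$ estimate for the transport equation and (9) give, for $t\le T$,
$$\|\langle v\rangle(g-\tilde g)(t)\|_{L^2}\lesssim_T\int_1^t\|u-\tilde u\|_{L^2}\,ds.$$
By (5), the boundedness of $K$ and Gronwall's lemma, $\|(\Psi u-\Psi\tilde u)(t)\|_{L^2}$ obeys the same bound. Hence the iterates $\Psi^n0$ converge in $L^\infty(1,T;L^2)$ for every $T$. By Fatou's lemma the limit lies in the ball. It is a fixed point, and so yields a global solution of (1).

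The bound on $\hat\rho$ is contained in $\|u\|_X\le\varepsilon$. Then (3) follows from the Hausdorff–Young inequality.

**The $L^1$ bound.** Substitute $\zeta=\tilde\zeta+sk$ in $\mathcal N$ to get
$$2\pi\,\mathcal N[\hat g](s,k,\eta)=\int\widetilde E(s,\tilde\zeta+sk)\,\hat g(s,-\tilde\zeta/s,\eta-sk-\tilde\zeta)\,d\tilde\zeta.$$
Differentiating this formula gives
$$|\partial_\eta\mathcal N[\hat g]|+s^{-1}|\partial_k\mathcal N[\hat g]|\lesssim P_u+P_{\partial_\xi u}. \tag{16}$$
By Proposition 6, $\|\partial_\xi S[u]\|_X\lesssim\varepsilon_0+M+\varepsilon\|\partial_\xi u\|_X$.

Now differentiate $(1-\mathcal K)\Psi u=S[u]$ in $k$, apply (8), and divide by $t$. By (H), $|\partial_kK(t,k)|\lesssim t|k|e^{-\lambda_0|kt|^{1/2}}$. Lemma 4 and $s/t\le1$ therefore give
$$\|\partial_\xi\Psi u\|_X\lesssim\|\partial_\xi S[u]\|_X+\|\Psi u\|_X\lesssim\varepsilon_0+M+\varepsilon\|\partial_\xi u\|_X.$$
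By induction the iterates, and hence their limit, satisfy $\|\partial_\xi u\|_X\lesssim\varepsilon_0+M$.

The function $R(t,z)=t\rho(t,tz)$ has Fourier transform $u(t,\cdot)$, so $\|\partial_z^nR\|_{L^1}\lesssim\|\xi^nu\|_{H^1}$. This proves (3) for $p=1$. Interpolation gives the other values of $p$.

**Asymptotics.** Constants may now depend on $M$. Set
$$S_\infty(\xi)=\hat g(1,0,\xi)-i\xi\int_1^\infty\mathcal N[\hat g](s,0,\xi)\,ds.$$
By (14) and (16), uniformly in $\xi$,
$$|S[u](t,\xi)-S_\infty(\xi)|\lesssim t^{-1}+\int_1^\infty\min(1,s/t)\,s^{-3/2+\delta}ds\lesssim t^{-1/2+\delta}.$$
For $\xi>0$, formula (8) reads
$$u(t,\xi)=S[u](t,\xi)+\int_0^{\xi(1-1/t)}G_m(y)\,S[u]\big(t(1-y/\xi),\xi-y\big)\,dy,\qquad m=\frac1{1+\xi^2/t^2}.$$
Let $u_\infty(\xi)=S_\infty(\xi)+\int_0^\xi G_1(y)S_\infty(\xi-y)\,dy$, extended to $\xi<0$ by conjugation. The bounds on $G_m$ give $|u-u_\infty|\lesssim\langle\xi\rangle^2t^{-1/2+\delta}$. Interpolating with (a),
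$$|u-u_\infty|\lesssim t^{-2/5}e^{-c|\xi|^{1/2}}.$$
This is the first limit in (b), with $\hat R_\infty=u_\infty$. It also gives $t^2E(t,tz)=-R_\infty'(z)+O(t^{-2/5})$ uniformly in $z$.

Put $y=x+R_\infty'(v)\log t$. Then
$$\frac d{dt}\,g(t,y,v)=-E(t,y+tv)(\mu'+\partial_vg)+\big(tE(t,y+tv)+t^{-1}R_\infty'(v)\big)\partial_xg.$$
By (9), this is
$$O\big(t^{\delta}(t^{-7/5}+\langle y\rangle t^{-2})\big)=O(\langle x\rangle t^{-4/3}).$$
Integrating in time gives the second limit.

Finally, $u_\infty$ is continuous and $u_\infty(0)=\iint f_0$. If this number is nonzero, then $R_\infty$ is a nonzero $L^2$ function, so none of its derivatives vanishes identically. The first limit then shows that the rates in (3) are attained. ∎

## 6. Proof of Theorem 2

### 6.1 The data

The function $\mu$ is smooth and vanishes at infinity, so it has a critical point. After a Galilean change of frame we may assume $\mu'(0)=0$. Then $D_0=\int_0^\infty\phi$ is real, because $\operatorname{Im}D_0=-\pi\mu'(0)$.

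Let $\kappa=1/100$. Fix a smooth $\chi\ge0$ supported in $[1,1+\kappa]$, with $\int\chi=1$. Let $k_0$ be a large constant depending only on $\mu$. For large $n$ put
$$\alpha=\frac1{\log n},\qquad T=\frac{e^2k_0^2n^2}\alpha,\qquad\xi_0=k_0T,\qquad\tau=\frac T{nk_0}=e\sqrt{T/\alpha}.$$
The interval $I=[T,(1+\kappa)T]$ has length $N\tau$, where $N=\kappa k_0n$.

Define $\beta$ by $\hat\beta(k,\eta)=\chi(-nk)\chi(\eta)$. Thus $\beta=n^{-1}\beta_*(x/n,v)$ for a fixed Schwartz function $\beta_*$. Set
$$b=-4\pi\alpha\operatorname{Re}\beta,\qquad q=2\operatorname{Re}\big(e^{i(k_0x+\xi_0v)}\beta\big),\qquad f_0^n(x,v)=(b+\delta_nq)(x-v,v).$$
The amplitude $0<\delta_n\le e^{-N/8}$ is chosen in Section 6.4. Since $\xi_0\approx n^2\log n$, properties 1 and 2 of the theorem hold.

On the support of $\hat b$ we have $k\eta<0$. So $f^b=b(x-tv,v)$ has zero density for all $t\ge1$. On the support of $\hat q$ we have $\eta/k>T$. Hence the solution is given by free transport, with $E=0$, on $[1,T]$.

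For $t\ge T$ write $f=f^b+p$. Then
$$\partial_tp+v\partial_xp+E\partial_vp=-E\partial_v(\mu+f^b). \tag{17}$$
We now let $\mathcal K$ act on functions of $(t,k)$. Duhamel's formula gives
$$(1-\mathcal K-\mathcal L)\hat\rho=\delta_n\hat q(k,kt)+\hat{\mathcal Q},\qquad\hat{\mathcal Q}(t,k)=-\int_T^t\widehat{E\partial_vp}\,(s,k,k(t-s))\,ds, \tag{18}$$
where, for $k>0$,
$$\mathcal L\hat\rho(t,k)=\alpha\int_T^t\!\!\int\frac{lk(t-s)}{1+l^2}\,\chi(n(l-k))\,\chi(kt-ls)\,\hat\rho(s,l)\,dl\,ds.$$
The other half of $\hat b$ does not contribute for $k>0$ and $s\le t$, because
$$k(t-s)=(kt-ls)+(l-k)s. \tag{19}$$
Negative $k$ are obtained by conjugation. We use the norm $\|\rho\|_*=\||k|^{1/2}\langle k\rangle\hat\rho\|_{L^2}$.

### 6.2 An upper bound for the linear growth

**Lemma 7.** Let $k_0$, and then $n$, be large, and let $t'\in I$. Then $(1-\mathcal K-\mathcal L)^{-1}$ is bounded, uniformly in $n$ and $t'$, for the norm
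$$\Big(\int_T^{t'}e^{-6t/\tau}\|\rho(t)\|_*^2\,dt\Big)^{1/2}.$$

*Proof.* By (8), at fixed $k$ the operator $(1-\mathcal K)^{-1}$ has norm at most $c(k)=1+C_\mu(1+k^2)^{-1}$. It therefore suffices to show that $c(k)\mathcal L$ has norm at most $1/2$.

On the support of the kernel of $\mathcal L$ we have $l>k$, and (19) gives $T/n\le k(t-s)\le1.03\,T/n$. In particular $(t-s)/\tau\ge y:=k_0/k$. Conjugate $c(k)\mathcal L$ by the weight $e^{-3t/\tau}\langle k\rangle$. Its kernel with respect to the measure $l\,dl\,ds$ is then at most
$$1.03\,e^2\big(y^2+C_\mu k_0^{-2}y^4\big)e^{-3y}\cdot n\,\chi(n(l-k))\,\chi(kt-ls).$$
Since $\sup_ye^2y^2e^{-3y}=4/9$, the first factor is at most $1/2$ for large $k_0$. The second factor has integral at most $1$ against both $l\,dl\,ds$ and $k\,dk\,dt$. Schur's test finishes the proof. ∎

We fix such a $k_0$, large enough that also $1+|D_0|\le\kappa k_0^2$. Constants may now depend on $k_0$.

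### 6.3 A lower bound for the linear growth

Let $\rho_L$ solve $(1-\mathcal K-\mathcal L)\hat\rho_L=\hat q(k,kt)$. Put
$$\Gamma(t)=\int_T^te^{-3(s-T)/\tau}\|\rho_L(s)\|_*^2\,ds,$$
with $\Gamma=0$ for $t\le T$.

**Lemma 8.** For $t\in I$, $\hat\rho_L(t)$ is supported in $k_0/2\le|k|\le k_0$. For large $n$, $\Gamma((1+\kappa)T)\ge e^{N/2}$.

*Proof.* *Step 1: expansion in chains.* For $k>0$ put $\psi(k,\eta)=\hat\rho_L(\eta/k,k)/(1+k^2)$. Let $\mathcal R_k\in\mathcal A$ be the inverse of $(1+k^2)\mathbf 1+\phi$. Its total mass is $(1+k^2+D_0)^{-1}$. With $\zeta=ls$ and (19), the equation becomes
$$\psi=\mathcal R_k*_\eta\Big[\chi(n(k_0-k))\chi(\eta-\xi_0)+\alpha\iint\chi(n(l-k))\chi(\eta-\zeta)\Big(\eta-\zeta+\zeta\,\frac{l-k}l\Big)\psi(l,\zeta)\,d\zeta\,dl\Big].$$
Each iteration lowers $k$ by at least $1/n$. So the Neumann series $\psi=\sum_j\psi_j$ is finite. It is supported in $\{k<k_0,\ \eta>\xi_0\}$, which proves the support claim.

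Restrict to $k\ge k_1:=(1-0.95\kappa)k_0$, where only $j\le N$ occur. Then $\psi_j(k,\eta)\,d\eta$ is an integral over chains $k_0>l_0>\dots>l_j=k$. For a given chain define
$$c_i=\frac1{1+l_i^2+D_0}\ge\frac{0.99}{k_0^2},\qquad\omega_i=\xi_0\frac{l_{i-1}-l_i}{l_{i-1}}\ge\frac Tn,$$
$$\nu_i=c_i^{-1}\mathcal R_{l_i}*\chi,\qquad\tilde\nu_i=c_i^{-1}\mathcal R_{l_i}*(y\chi).$$
Write $Y_i=y_0+\dots+y_i$. The contribution of the chain is the nonnegative number
$$\Pi=c_0\,\chi(n(k_0-l_0))\prod_{i=1}^j\alpha\,\omega_i\,c_i\,\chi(n(l_{i-1}-l_i))$$
times the image, under $\eta=\xi_0+Y_j$, of the complex measure
$$\Omega=\nu_0(dy_0)\prod_{i=1}^j\Big[\Big(1+\frac{Y_{i-1}}{\xi_0}\Big)\nu_i(dy_i)+\frac1{\omega_i}\tilde\nu_i(dy_i)\Big]\qquad\text{on }\mathbb R_+^{j+1}.$$
Here $\int\nu_i=1$ and $\int e^{\lambda_0\sqrt y/2}(|\nu_i|+|\tilde\nu_i|)\le C$.

*Step 2: there is no cancellation.* We claim that, uniformly over the chains,
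$$\Omega(\{Y_j\le\kappa^2\xi_0\})=1+o(1)\qquad\text{as }n\to\infty. \tag{20}$$

The moments of $\nu_i$ and $\tilde\nu_i$ of order $m\ge1$ are bounded by $C_3^m(2m)!$. These numbers are the moments of the random variable $Z=C_3Z_0^2$, where $Z_0$ is exponential with mean one.

Expanding the product shows that $\Omega(\mathbb R_+^{j+1})-1$ is a polynomial with nonnegative coefficients in the moments of the $\nu_i$ and $\tilde\nu_i$. Replace each moment by its bound, and use $1+Y_i/\xi_0\le\prod_{i'=0}^j(1+y_{i'}/\xi_0)$. This gives
$$|\Omega(\mathbb R_+^{j+1})-1|\le(1+Cn/T)^j\,\big(\mathbb E(1+Z/\xi_0)^j\big)^{j+1}-1.$$
Both $j^2/\xi_0$ and $jn/T$ are $O(\alpha)$. Hence
$$\mathbb E(1+Z/\xi_0)^j\le1+\sum_{m=1}^j\Big(\frac{2C_3jm}{\xi_0}\Big)^m\le1+\frac{8C_3j}{\xi_0},$$
and the total mass of $\Omega$ is $1+O(\alpha)$.

For the tail, note that $(1+Y_j/\xi_0)^j\le e^{j\sqrt{Y_j/\xi_0}}\le e^{\lambda_0\sqrt{Y_j}/4}$ and $\sqrt{Y_j}\le\sum_i\sqrt{y_i}$. Therefore
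$$|\Omega|(\{Y_j>\kappa^2\xi_0\})\le C^{j+1}e^{-\lambda_0\kappa\sqrt{\xi_0}/4}=o(1),$$
because $j=o(\sqrt{\xi_0})$. This proves (20).

*Step 3: one long chain.* Integrate $\operatorname{Re}\psi$ over the rectangle $[k_1,k_0]\times[\xi_0,(1+\kappa^2)\xi_0]$, on which $\eta/k\in I$. By (20), each chain contributes at least $\Pi/2$.

Keep only $j=J=\lfloor0.9N\rfloor$. All chains of this length stay above $k_1$. After integration in $l_i$, each step contributes a factor of at least
$$\alpha\cdot\frac Tn\cdot\frac{0.99}{k_0^2}\cdot\frac1n=0.99e^2>e^{1.98}.$$
So the integral is $\gtrsim n^{-1}e^{1.98J}$. By Cauchy–Schwarz, $\int_I\|\rho_L\|_*^2\,dt\ge n^{-C}e^{3.56N}$. The weight in $\Gamma$ is at least $e^{-3N}$ on $I$, and the lemma follows. ∎

### 6.4 The nonlinear solution

Let $t_*\in I$ maximize $e^{-(t-T)/(4\tau)}\Gamma(t)$. By Lemma 8 and maximality,
$$\Gamma(t_*)\ge e^{N/4},\qquad\Gamma(t_*-\tau)\le e^{-1/4}\Gamma(t_*). \tag{21}$$
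Put
$$w(t)=e^{3(t_*-t)/(2\tau)},\qquad a=\alpha\tau^{-2},\qquad\delta_n=\frac a{w(T)\,\Gamma(t_*)^{1/2}}.$$
Then $\delta_n\le w(T)\delta_n\le ae^{-N/8}$, as required in Section 6.1. Write $\|\rho\|_{[t']}^2=\int_T^{t'}\|\rho\|_*^2\,dt$. By construction, $\|w\,\delta_n\rho_L\|_{[t_*]}=a$.

Suppose that the solution exists up to $t'\in[T,t_*]$ and that $\|w\rho\|_{[t']}\le2a$. Since $\|E\|_{H^2}\lesssim\|\rho\|_*$, we have
$$\|wE\|_{L^2(T,t';H^2)}\lesssim a,\qquad\tau\int_T^{t'}\|E\|_{H^2}\,dt\lesssim\tau^{3/2}a\le1. \tag{22}$$

Define
$$\mathcal P(t)^2=\sum_{i+j\le2}(2\tau)^{-2j}\|\partial_x^i\partial_v^jp(t)\|_{L^2}^2.$$
For $t\in I$ and $i+j\le2$,
$$|\partial_x^i\partial_v^{j+1}f^b|\lesssim\frac\alpha n\,\tau^{j+1}\langle v\rangle^{-1}\lesssim\tau^j\langle v\rangle^{-1}.$$
Differentiate (17). The commutator with $v\partial_x$ costs at most $\tau^{-1}\mathcal P$. By Sobolev embedding in $x$, the commutator with $E\partial_v$ costs at most $C\tau\|E\|_{H^2}\mathcal P$. Thus
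$$\tfrac d{dt}\mathcal P\le\big(\tau^{-1}+C\tau\|E\|_{H^2}\big)\mathcal P+C\|E\|_{H^2}.$$
Also $w(T)\mathcal P(T)\le n^Cw(T)\delta_n\le a$. By Gronwall's lemma and (22),
$$w(t)\mathcal P(t)\lesssim a+\int_T^te^{-(t-s)/(2\tau)}w(s)\|E(s)\|_{H^2}\,ds\lesssim\tau^{1/2}a.$$
Since $\|E\partial_vp\|_{H^1_xL^2_v}\lesssim\tau\|E\|_{H^2}\mathcal P$, it follows that
$$\|w^2E\partial_vp\|_{L^2(T,t';H^1_xL^2_v)}\lesssim\tau^{3/2}a^2.$$

Now $w(t)^2=e^{-3(t-s)/\tau}w(s)^2$, so Cauchy–Schwarz gives
$$|w(t)^2\hat{\mathcal Q}(t,k)|^2\lesssim\tau\int_T^tw(s)^4\,\big|\widehat{E\partial_vp}\,(s,k,k(t-s))\big|^2ds.$$
Integrate against $\langle k\rangle^2|k|\,dt\,dk$ and substitute $\eta=k(t-s)$. This yields $\|w^2\mathcal Q\|_{[t']}\lesssim\tau^2a^2=\alpha a$. By (18), Lemma 7 and $w\ge1$,
$$\|w(\rho-\delta_n\rho_L)\|_{[t']}\le\|w^2(\rho-\delta_n\rho_L)\|_{[t']}\lesssim\alpha a. \tag{23}$$
For large $n$ this improves the assumption to $\|w\rho\|_{[t']}\le3a/2$. By continuity and the continuation criterion, the solution exists up to $t_*$, and (23) holds with $t'=t_*$.

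Let $I_*=[t_*-\tau,t_*]\cap I$. By (21),
$$\int_{I_*}\|w\,\delta_n\rho_L\|_*^2\,dt\ge(1-e^{-1/4})\,a^2.$$
On $I_*$ we have $w\le e^{3/2}$, and $\hat\rho_L$ is supported in $k_0/2\le|k|\le k_0$. Restricting (23) to these frequencies gives $\int_{I_*}\|\partial_x\rho\|_{L^2}^2\,dt\gtrsim a^2$. Hence there is $t_n\in I_*$ with
$$\|\partial_x\rho(t_n)\|_{L^2}\gtrsim a\tau^{-1/2}\approx\alpha^{9/4}\,T^{-5/4}.$$
For large $n$ this exceeds $t_n^{-4/3}$, which is property 3. ∎

## References

1. J. Bedrossian, *Nonlinear echoes and Landau damping with insufficient regularity*, arXiv:1605.06841.
2. J. Bedrossian, N. Masmoudi, C. Mouhot, *Landau damping: paraproducts and Gevrey regularity*, Ann. PDE 2 (2016).
3. J. Bedrossian, N. Masmoudi, C. Mouhot, *Landau damping in finite regularity for unconfined systems with screened interactions*, Comm. Pure Appl. Math. 71 (2018).
4. I. Gelfand, D. Raikov, G. Shilov, *Commutative Normed Rings*, Chelsea, 1964.
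5. Y. Guo, W. Strauss, *Nonlinear instability of double-humped equilibria*, Ann. Inst. H. Poincaré Anal. Non Linéaire 12 (1995).
6. D. Han-Kwan, Toan T. Nguyen, F. Rousset, *Asymptotic stability of equilibria for screened Vlasov–Poisson systems via pointwise dispersive estimates*, arXiv:1906.05723.
7. L.-B. He, Y. Luo, *Large-box transition in nonlinear Landau damping for the Vlasov–Yukawa equation*, arXiv:2609.15238.
8. L. Huang, Q.-H. Nguyen, Y. Xu, *Sharp estimates for screened Vlasov–Poisson system around Penrose-stable equilibria in $\mathbb R^d$, $d\ge3$*, arXiv:2205.10261.
9. L. Huang, Q.-H. Nguyen, Y. Xu, *Nonlinear Landau damping for the 2d Vlasov–Poisson system with massless electrons around Penrose-stable equilibria*, arXiv:2206.11744.
10. M. Iacobelli, S. Rossi, K. Widmayer, *On the stability of vacuum in the screened Vlasov–Poisson equation*, arXiv:2410.17978.
11. A. D. Ionescu, B. Pausader, X. Wang, K. Widmayer, *Nonlinear Landau damping and wave operators in sharp Gevrey spaces*, arXiv:2405.04473.
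12. Trinh T. Nguyen, *Derivative estimates for screened Vlasov–Poisson system around Penrose-stable equilibria*, arXiv:2004.05546.
13. D. Wei, *Nonlinear stability of the one dimensional screened Vlasov Poisson equation*, arXiv:2411.13798.
14. C. Zillinger, *On echo chains in Landau damping: self-similar solutions and Gevrey 3 as a linear stability threshold*, arXiv:2001.00513.
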